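\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Ithm}{Theorem}
\newtheorem{Icor}[Ithm]{Corollary}
\newtheorem*{hyp}{Hypothesis}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\cO}{\mathcal O}\newcommand{\cE}{\mathcal E}\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}\newcommand{\bA}{\mathbb A}\newcommand{\bT}{\mathbb T}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}\newcommand{\fN}{\mathfrak N}
\newcommand{\fP}{\mathfrak P}\newcommand{\fQ}{\mathfrak Q}
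\newcommand{\bq}{\mathbf q}\newcommand{\bd}{\mathbf d}\newcommand{\bv}{\mathbf v}
\newcommand{\be}{\mathbf e}\newcommand{\bH}{\mathbf H}\newcommand{\bR}{\mathbf R}
\newcommand{\sL}{\mathsf L}\newcommand{\sh}{\mathsf h}\newcommand{\N}{\mathrm N}
\newcommand{\uf}{\varpi}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ch}{char}

\begin{document}
\title[The anticyclotomic main conjecture for Hilbert modular forms]{The anticyclotomic Iwasawa main conjecture for Hilbert modular forms of arbitrary even weights}
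\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the equality in the definite anticyclotomic main conjecture for non-CM ordinary Hilbert modular forms of arbitrary even weights. The prime $p\geq7$ may decompose in any way in the CM field. We assume the Taylor--Wiles condition, and either a non-anomalous condition at $p$ or multiplicity one modulo $p$. The lower bound for the Selmer group comes from endoscopic congruences on a definite unitary group in three variables, and no Eisenstein congruence is used. The upper bound and the vanishing of the $\mu$-invariant need only the Taylor--Wiles condition.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main results}
Let $K$ be a CM field, $F$ its maximal totally real subfield, $d=[F:\Q]$, and $p$ an odd prime. Let $f$ be a Hilbert newform over $F$ with trivial central character and even weights $k_\sigma\geq2$. Write $\pi$ for its automorphic representation and $\fn$ for the prime-to-$p$ part of its level. Let $E/\Q_p$ be a large finite extension with integers $\cO$ and uniformizer $\uf$. Let $\rho:G_F\to\GL_2(\cO)$ be the Galois representation of $f$, twisted so that its determinant is the cyclotomic character $\epsilon$. It acts on $T=\cO^2$, on $V=T[1/p]$ and on $A=V/T$. We always assume the following.
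\begin{itemize}
\item[(ORD)] For each $v\mid p$, $\pi_v$ is a nearly ordinary principal series. Thus there is an exact sequence $0\to F^+_vV\to V\to F^-_vV\to0$, and $G_{F_v}$ acts on $F_v^-V$ by a character $\psi_v$ which is $x\mapsto\prod_\sigma\sigma(x)^{(k_\sigma-2)/2}$ on an open subgroup of $\cO_{F,v}^\times$.
\item[(ST)] The root number of $L(f/K,s)$ is $+1$.
\item[(TW)] The restriction of $\bar\rho$ to $G_{K(\zeta_p)}$ is absolutely irreducible.
\end{itemize}
Let $K_\infty/K$ be the anticyclotomic $\Z_p^d$-extension, $\Gamma$ its Galois group and $\Lambda=\cO[[\Gamma]]$. The minimal Selmer group is
\[
\Sel(K_\infty,A)=\ker\Big(H^1(K_\infty,A)\to\prod_{w\nmid p}H^1(K_{\infty,w},A)\times\prod_{w\mid p}H^1(K_{\infty,w},F^-A)\Big).
\]
Let $\theta(f)\in\Lambda$ be the theta element of a primitive $p$-stabilized quaternionic form attached to $f$ (Section~\ref{s:theta}). Its square $L_p(K_\infty,f)$ interpolates the central values of the anticyclotomic twists of $f$. The main conjecture says that $L_p(K_\infty,f)$ generates the characteristic ideal of $\Sel(K_\infty,A)^\vee$.

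\begin{Ithm}\label{T1}
Assume (ORD), (ST) and (TW). Then $\Sel(K_\infty,A)^\vee$ is $\Lambda$-torsion, both it and $\theta(f)$ have trivial $\mu$-invariant, and
$\ch_\Lambda\Sel(K_\infty,A)^\vee$ divides $L_p(K_\infty,f)$.
\end{Ithm}

For the equality we need one of two further hypotheses.

\begin{hyp}[NA]
For every place $w\mid v\mid p$ of $K$, the character $\bar\psi_v^2$ is non-trivial on $G_{K_w(\zeta_p)}$.
\end{hyp}

This puts no condition on $\fn$. If $p$ is unramified in $K$ and $f$ has parallel weight and level prime to $p$, it says that $\mathbf a_v(f)^{2[K_w:F_v]}\not\equiv1\pmod\uf$ for the Hecke eigenvalue $\mathbf a_v(f)$.

\begin{hyp}[MO]
We have $\fn=\fn^+\fn^-$, with $\fn^+$ a product of split primes and $\fn^-$ a square-free product of inert primes. For $v\mid p\fn^-$ the representation $\bar\rho|_{G_{F_v}}$ is not scalar. The ordinary forms modulo $\uf$ of Eichler level $\fn^+$ on the definite quaternion algebra of discriminant $\fn^-$, with the weight and the $T$- and $U$-eigenvalues of $f$, form a line.
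\end{hyp}

\begin{Ithm}\label{T2}
Assume (ORD), (ST) and (TW), that $p\geq7$ and that $f$ has no complex multiplication. If (NA) or (MO) holds, then
\[
\ch_\Lambda\Sel(K_\infty,A)^\vee=(L_p(K_\infty,f))\quad\text{in }\Lambda .
\]
\end{Ithm}

For $\fp\mid p$ let $K_{\fp,\infty}\subset K_\infty$ be the $\fp$-anticyclotomic $\Z_p^{[F_\fp:\Q_p]}$-extension. Let $\Lambda_\fp$ be its Iwasawa algebra and $L_p(K_{\fp,\infty},f)$ the image of $L_p(K_\infty,f)$.

\begin{Icor}\label{C3}
In Theorem~\ref{T2}, suppose also that $\bar\psi_v$ is non-trivial on $G_{K_w}$ for all $w\mid v\mid p$, as is automatic under (NA). Then for every $\fp\mid p$,
\[
\ch_{\Lambda_\fp}\Sel(K_{\fp,\infty},A)^\vee=(L_p(K_{\fp,\infty},f)).
\]
In particular, the divisibility of Wang \cite[Theorem 1]{Wang}, under his hypotheses $(\mathrm{CR}^+)$, (PO) and $(\fn^+\text{-DT})$ and with $(\fn,D_{K/F})=1$, is an equality whenever $p\geq7$ is unramified in $K$, $f$ is not CM and (TW) holds.
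\end{Icor}

We do not prove the equality for $p\leq5$, for CM forms, or when (NA) and (MO) both fail. These last two hypotheses serve only to control the constant $\xi$ of Proposition~\ref{defect}.

\subsection{Strategy of the proof}
\begin{itemize}
\item Sections 2 and 3 treat Selmer groups and theta elements. In Sections 4 and 5 we prove Theorem~\ref{T1} by the method of Bertolini and Darmon. We raise the level at primes whose Frobenius is a complex conjugation. Such primes exist even if $\zeta_p\in K$, when there are no admissible primes in the usual sense.
\item In Section 6 we show that the main conjecture descends along solvable totally real extensions. We have no Euler system for the twists of $f$ which are not self-dual. Instead we raise the level so as to move their Selmer groups away from a hypothetical extra zero of $\theta(f)$.
\item We may therefore suppose that $\zeta_{p^n}\in K$. Then $\epsilon\equiv1\pmod{p^n}$ on $G_K$, and central $L$-values become congruent to values at the edge of the critical strip. The latter are Petersson norms of endoscopic forms on $\mathrm U(3)$, so their zeros produce congruences and Selmer classes. This is Section 8. The comparison loses a constant, which is bounded in Section 7. Section 9 finishes the proof.
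\end{itemize}

\subsection{Historical remark}
For $F=\Q$ the upper bound for the Selmer group is due to Bertolini and Darmon \cite{BD}. It was developed by Howard \cite{How}, Pollack and Weston \cite{PW}, Chida and Hsieh \cite{CH} and Sweeting \cite{Swe}. Over totally real fields it was studied by Longo \cite{Lon} and Van Order \cite{VO} in weight two. Wang \cite{Wang} proved it for parallel weight $k<p-1$, under ramification hypotheses and assuming Ihara's lemma. Xie \cite{Xie} removed that assumption, and Manning and Shotton \cite{MS} proved the lemma for large image.

The earlier proofs of the opposite divisibility for such forms that we know of rest on Eisenstein congruences. For $F=\Q$ see Skinner and Urban \cite{SU}, Bertolini, Longo and Venerucci \cite{BLV}, and Longo, Pati and Vigni \cite{LPV}, who treat square-free level and $p>k+1$. Over totally real fields the closest result is Wan's divisibility \cite{Wan}. It concerns parallel weight Hida families of trivial character, with $p$ unramified in $F$ and split in $K$, under conditions on the level. We do not use these results.

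We borrow several ideas. Ultraproducts of auxiliary primes come from \cite{Swe}, and the use of imprimitive level raised forms from \cite{Xie}. Lifting deep congruences goes back to Ramakrishna; see \cite{FKP,Swe}. Comparing congruent forms is the method of \cite{GV}, and quadratic base change is used in a related way in \cite{Wan,BCS}. Section 7 is close in spirit to \cite{BKM}. Harris, Li and Skinner \cite{HLS} proposed obtaining Selmer classes from norms of theta lifts. Our formula for the norm is modelled on that of Gross \cite{Gro}.

\subsection{Notations and conventions}
We enlarge $\cO$ freely. We write $a\sim b$ if $a$ and $b$ differ by a unit, $*$ for the involution of $\Lambda$, and $\val$ for the valuation with $\val(p)=1$. Class field theory sends uniformizers to arithmetic Frobenius elements. We put $\psi=\prod\psi_v$, a character of $F_p^\times$, and $\cO_p=\cO_F\otimes\Z_p$. The letters $\ell,q$ denote primes of $F$ not above $p$, and $q$ also denotes its own norm. We put $a_\ell=\tr\rho(\Frob_\ell)$, and $\fm$ is the maximal ideal of $\bar\rho$ in a Hecke algebra. The projection $\Z_p^\times\to1+p\Z_p$ is $\la\cdot\ra$. Base changes of $f$ are again called $f$. A \emph{point} is a continuous character $\Gamma\to\overline\Q_p^\times$.

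\section{Selmer groups}
\subsection{Characteristic elements}
Let $\tau$ be a finite order character of $G_F$. In Section 8, where $p$ splits and $F\ne\Q$, we also allow $\tau=\epsilon^{-1/2}$. Put $\mathbf T=T\otimes\tau\otimes\Lambda$. Let $\Sigma$ be a finite set of places containing those above $p\infty$ and those where $T\otimes\tau$ ramifies. Consider
\[
C^\Sigma=\mathrm{Cone}\Big(R\Gamma(G_{K,\Sigma},\mathbf T)\to\bigoplus_{w\mid p}R\Gamma(K_w,F^-\mathbf T)\Big)[-1].
\]
By (TW), duality and the Euler characteristic formulas, it is represented by a square matrix over $\Lambda$ in degrees $1$ and $2$. Its formation commutes with change of coefficients \cite{Nek}. Call its determinant $D^\Sigma_\tau$.

For $w\nmid p\infty$ let $P_w$ be a characteristic element of $H^2(K_w,\mathbf T)$. If $w$ is split over $F$, then $P_w=\det(1-\Frob_w\mid (V\tau(-1))_{I_w}\otimes\Lambda)$, which is prime to $\uf$. Otherwise $w$ splits completely in $K_\infty$ and $P_w$ is a non-zero constant. Put
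\[
D_\tau=D_\tau^\Sigma\Big/\prod_{w\in\Sigma,\ w\nmid p\infty}P_w,\qquad D(f,K)=D_1 .
\]
Over $\Lambda[1/p]$, $D_\tau$ is the determinant of the Selmer complex $C$ with unramified conditions away from $p$.

A point $\chi$ is \emph{good} if $\psi\tau\chi$ and $\psi\tau^{-1}\chi^{-1}$ are non-trivial on $G_{K_w}$ for all $w\mid p$. For rational coefficients, $\Sel$ denotes the classes which are unramified away from $p$ and have trivial image in $H^1(K_w,F^-)$ for $w\mid p$.

\begin{lm}\label{control}
\begin{enumerate}
\item For $w\mid p$ the ideal $\fa_w=(\psi\tau(g)[g]-1:g\in G_{K_w})$ lies in no height one prime of $\Lambda$. So the points which are not good lie in a closed set of codimension at least two.
\item $D(f,K)$ generates $\ch_\Lambda\Sel(K_\infty,A)^\vee$, and $D(f,K)^*\sim D(f,K)$.
\item On good points, $\dim\Sel(K,V\tau\chi)$ is upper semicontinuous. It is positive exactly where $D_\tau$ vanishes, and it equals $\dim\Sel(K,V\tau^{-1}\chi^{-1})$.
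\item If $F'/F$ is abelian and totally real, the image of $D(f,KF')$ in $\Lambda[1/p]$ is $\prod_\tau D_\tau$ up to a unit, with $\tau$ running over the characters of $\Gal(F'/F)$.
\end{enumerate}
\end{lm}
\begin{proof}
If (1) fails, then the decomposition group $\Gamma_w$ has rank one and $\psi\tau$ factors through it. Note that $\psi_v$ has infinite order, since $\pi_v$ is a principal series. If $v$ is not split, this is a contradiction, because $F_v^\times$ has trivial image in $\Gamma_w$. If $v$ is split, rank one forces $F=\Q$. Let $y$ generate a positive power of $w$. Then $y/\bar y\in K_w^\times$ has trivial image in $\Gamma$, while $\psi(y/\bar y)$ has complex absolute value greater than $1$.

Poitou--Tate duality gives, up to the involution,
\begin{equation}\label{PT}
0\to\Sel(K_\infty,A)^\vee\to H^2(C^\Sigma)\to\bigoplus_{w\in\Sigma,\,w\nmid p}H^2(K_w,\mathbf T)\oplus\bigoplus_{w\mid p}H^2(K_w,F^+\mathbf T)\to0 .
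\end{equation}
The terms at $p$ are pseudo-null by (1). This proves (2); the symmetry comes from complex conjugation. For an Artinian quotient $R$ of $\Lambda[1/p]$ supported at a good point, $H^1(C\otimes R)$ is the Selmer group of $V\tau\otimes R$, and $H^2(C\otimes R)$ is dual to that of the dual representation. This gives (3). Part (4) is Shapiro's lemma.
\end{proof}

Let $\fP\neq(\uf)$ be a height one prime. A \emph{slice at $\fP$} is a map $\Lambda\to\bA=E[[t]]$, $\gamma\mapsto x(\gamma)\exp(tl(\gamma))$. Here $x$ is a general good point of the divisor of $\fP$, and $l\in\Hom(\Gamma,E)$ is transversal to that divisor. We can arrange that $\ord_t=\ord_\fP$ on finitely many given elements. Put $\bA_j=\bA/t^j$. If $D_\tau\neq0$, the proof of (3) gives
\begin{equation}\label{slice}
\dim_E\Sel(K,V\tau\otimes\bA_j)\leq\ord_\fP D_\tau,\quad\text{with equality for large }j.
\end{equation}

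\subsection{Auxiliary primes}
We use the formalism of \cite[\S2]{Swe}. Fix a non-principal ultrafilter on the positive integers $m$. Limits in $m$ and the words ``almost all $m$'' refer to it. An \emph{auxiliary prime} is a sequence $\bq=(q_m)$ of primes of $F$ with norms tending to infinity. Its Frobenius is $\gamma_\bq=\lim\Frob_{q_m}\in G_F$.

For a finite set $Q$ of auxiliary primes and a finite module $N$, let $H^1_Q(K,N)$ be the ultraproduct of the groups $H^1(G_{K,\Sigma\cup Q_m},N)$, whose orders are bounded. Extend this to compact and rational coefficients by taking limits and inverting $p$. Do the same over $F$ and for local cohomology. Long exact sequences, local and global duality and the Greenberg--Wiles formula pass to the limit.

Let $c$ be a complex conjugation. An irreducible subgroup of $\mathrm{SL}_2(\overline{\mathbf F}_p)$ contains $-1$. Hence (TW) gives an element of $G_{K_\infty}$ which acts on $T$ as $-1$.

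\begin{lm}\label{cheb1}
Let $0\ne b\in H^1_Q(K,T/\uf)$. There is an inert auxiliary prime $\bq\notin Q$ with $\rho(\gamma_\bq)=\rho(c)$ at which $b$ is unramified and non-zero.
\end{lm}
\begin{proof}
We treat each $m$ separately. Write $b=b^++b^-$ in eigenvectors for $c$. The element $-1$ shows that restriction to $\ker\rho|_{G_K}$ is injective. By irreducibility, the values of a non-zero $b^\pm$ on this kernel span $T/\uf$. So $b((ch)^2)=(1+c)b^+(h)+(1-c)b^-(h)$ is non-zero for some $h$ in the kernel. Apply Chebotarev's theorem to $ch$.
\end{proof}

\begin{lm}\label{cheb2}
Suppose $f$ is not CM. Let $L\supset K$ be finite and Galois over $F$, and let $\mathcal G$ be the Galois group over $F$ of the field generated by $L$, $K_\infty$ and the field cut out by $\rho$.
\begin{enumerate}
\item For $u\in\Z_p^\times$ and $\gamma_0\in\Gamma$ close to $1$, some $\gamma\in G_L$ has image $\gamma_0$ and has eigenvalues $u,1$ on $V$.
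\item Let $W,W'$ be non-isomorphic absolutely irreducible representations of $\mathcal G$ with infinite image. Let $b\in H^1_Q(F,W)$ and $b'\in H^1_Q(F,W')$ be non-zero. As $\bq$ runs over the auxiliary primes with given Frobenius in $\mathcal G$, the values $(b(\Frob_\bq),b'(\Frob_\bq))$ of representing cocycles are Zariski dense in $W\oplus W'$.
\end{enumerate}
\end{lm}
\begin{proof}
The representation $V$ stays absolutely irreducible on open subgroups. So $\mathrm{Lie}\,\mathcal G=\mathfrak s\oplus\Q_p\oplus\Gamma[1/p]$, with $\mathfrak s\subset\mathfrak{sl}(V)$ semisimple and $\Q_p$ the scalars. Inertia elements above $1+p\Z_p\subset\cO_{F,v}^\times$, for $v\mid p$, give an element of $\mathfrak s$ with eigenvalues $\pm1$. This proves (1).

Since the Lie algebra is reductive, $H^1(\mathcal G,W\oplus W')=0$. So $b$ and $b'$ restrict to non-zero equivariant homomorphisms on the kernel of the map from the ultrapower of $G_F$ to $\mathcal G$. Their joint image is a subgroup spanning $W\oplus W'$ over $E$, and each of its cosets is Zariski dense. Apply Chebotarev's theorem for each $m$.
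\end{proof}

\section{Automorphic forms on quaternion algebras}\label{s:theta}
\subsection{Ordinary forms and theta elements}
By (ST) and the theorem of Tunnell and Saito, there is a definite quaternion algebra $B\supset K$ over $F$, split at $p$ and at the primes split in $K$, with the following property. At every non-split $\ell$, the transfer of $\pi_\ell$ has a unique $K_\ell^\times$-fixed line. Let $U^p=\prod U_\ell$, where $U_\ell$ fixes this line and contains $K_\ell^\times$ if $\ell$ is not split. For split $\ell$, let $U_\ell$ be the units of an Eichler order of level $\fn$ containing $\cO_{K,\ell}$.

Consider continuous functions $\varphi$ on $B^\times\backslash\widehat B^\times/\widehat F^\times U^p$ satisfying $\varphi(g\smat xy0z)=\psi(x/z)\varphi(g)$ for $\smat xy0z\in\GL_2(\cO_p)$. For $x\in\cO_p\cap F_p^\times$ put $U_x=\sum_{y\in\cO_p/x}\smat xy01$. The \emph{ordinary forms} are those fixed by $e=\lim U_p^{k!}$. We use Hida's control theorem \cite{Hida}. The $\cO$-valued ordinary forms make up a lattice in the classical nearly ordinary forms with the weight and the type at $p$ of $f$. At neat level their formation commutes with change of coefficients, also when the weight varies.

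Let $\varphi_f$ generate the line attached to $f$, with $\varphi_f\not\equiv0\pmod\uf$. Then $T_\ell\varphi_f=a_\ell\varphi_f$ and $U_x\varphi_f=\psi(x)\varphi_f$.

At a prime $q$ of maximal level let $V_q=\diag(1,\uf_q)$. By strong approximation, $(\varphi_1,\varphi_2)\mapsto\varphi_1+V_q\varphi_2$ is injective modulo $\uf$ after localizing at $\fm$. This is the only form of Ihara's lemma we use. It shows, for example, that using the spherical vector at a prime $\ell\nmid\fn$ ramified in $K$ changes the theta element below only by a factor $2$.

Choose $g_p\in\GL_2(F_p)$ such that the line spanned by its second column is not $K_v$-stable for any $v\mid p$. Let $\varphi$ be a locally constant eigenform with $U_x\varphi=\psi(x)\varphi$. For $x$ divisible by a high power of $p$ put
\begin{equation}\label{theta}
\theta_x(\varphi)=\psi(x)^{-1}\sum_{z\in K^\times\widehat F^\times\backslash\widehat K^\times/C_x}\varphi\big(zg_p\diag(x,1)\big)[z].
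\end{equation}
Here $C_x\subset\widehat\cO_K^\times$ is the stabilizer of the lattice $g_p\diag(x,1)\cO_p^2$. These elements are compatible and define an element $\theta(\varphi)$ of the completed group ring of $\Gamma$. Reducing $\varphi_f$ modulo powers of $\uf$ we obtain $\theta(f)=\theta(f,K)\in\Lambda$. Up to a unit it does not depend on $g_p$. Conjugating by an element of $B$ which induces $c$ on $K$ gives $\theta(f)^*\sim\theta(f)$.

\begin{lm}\label{artin}
Let $F'/F$ be cyclic and totally real, and suppose our hypotheses hold over $KF'$. The image of $\theta(f,KF')^2$ in $\Lambda[1/p]$ is divisible by $\theta(f,K)^2$. If $F'/F$ is quadratic with character $\tau$, the quotient is $\theta(f\otimes\tau,K)^2$ up to a unit of $\Lambda[1/p]$.
\end{lm}
\begin{proof}
For each finite order $\tau$, modular symbols for $\GL_2$ over $K$ give $L_\tau\in\Lambda[1/p]$ with the following property \cite{Jan}. Let $\chi$ have finite order and be sufficiently ramified at every $w\mid p$. Then $L_\tau(\chi)$ is the central value of $L(f/K,\tau\chi,s)$, divided by a fixed period and by the $\varepsilon$-factors of the characters $F^+V\otimes\tau\chi$ at the places above $p$. By Waldspurger's formula, $\theta(f)\theta(f)^*$ has the same interpolation property for $\tau=1$, up to a unit of $\Lambda[1/p]$ (\cite{Hung}, and \cite{Dis} for general test vectors). Such $\chi$ are Zariski dense. The lemma follows, since $L$-functions are inductive and $\varepsilon$-factors are inductive up to a constant.
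\end{proof}

\subsection{The analytic $\mu$-invariant}
The next proof is Vatsal's \cite{Vat}, adapted to our test vectors.

\begin{prop}\label{mu}
We have $\theta(f)\not\equiv0\pmod\uf$. The same holds for its image in $\Lambda_\fp$ if $\bar\psi_v$ is non-trivial on $G_{K_w}$ for all $w\mid p$.
\end{prop}
\begin{proof}
Let $\varphi=\varphi_f\bmod\uf$. Let $\Delta$ be the torsion subgroup of the ring class group of conductor $p^\infty$; the quotient is $\Gamma$. If $\theta(\varphi)=0$, then
\[
\sum_{\delta\in\Delta}\varphi(\delta zg_p\diag(x,1))=0
\]
for all $z$ and all sufficiently divisible $x$. Fix $\fp\mid p$. Let $\Delta_1\subset\Delta$ consist of the classes of ideles with $\fp$-component in $K^\times F_\fp^\times$. It is the product of a $2$-group coming from the non-split $\ell$, which fixes $\varphi$, and of the torsion subgroups of $K_v^\times/F_v^\times$ for $v\mid p$, $v\neq\fp$. Fix the components of $x$ away from $\fp$. The sum over $\Delta_1$ then replaces $\varphi$ by a sum $\varphi'$ of right translates of $\varphi$ away from $\fp$.

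We claim that $\varphi'\neq0$, and treat one $v\neq\fp$ at a time. An ordinary eigenvector is the image of the characteristic function of $\cO_{F,v}\subset\mathbf P^1(F_v)$ under a non-zero map from a principal series \cite{Eme}. The kernel of this map is zero, or a line of nowhere vanishing sections on which the group acts by $\bar\psi_v\circ\det$. Our sum is the image of a non-zero section supported on finitely many small discs. This proves the claim.

Put $g_i=(g_p)_\fp\diag(\uf_\fp^{2i},1)$, and let $Y$ be a Shimura set on which $\varphi'$ is defined. Its \emph{components} are the fibres of the reduced norm. Let $Y'$ be the union of the components meeting $\widehat K^\times g_i$. It does not depend on $i$, and it comprises all or half of the components. If $\varphi'$ vanished on $Y'$, then $a_\ell\equiv0$ for almost all inert $\ell$, contrary to (TW). So $\varphi'|_{Y'}$ is an eigenform for the $T_\ell$ with $\ell$ split. By (TW) it is not Eisenstein, so it is non-constant on some component.

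Let $\delta_1=1,\dots,\delta_r$ represent $\Delta/\Delta_1$. By the theorem of Cornut and Vatsal \cite[Corollary 2.10]{CV}, for large $i$ the image of $z\mapsto(\delta_jzg_i)_j\in Y^r$ is a union of products of components. So we can change $\varphi'(zg_i)$ without changing the other $\varphi'(\delta_jzg_i)$. The sum of these values is therefore not always zero, a contradiction.

For $\Lambda_\fp$ the sum at $v\ne\fp$ is over the maximal compact subgroup of $K_v^\times/F_v^\times$. The resulting section can lie in the exceptional line only if $v$ is not split and $\bar\psi_v\circ\N_{K_w/F_v}=1$. The rest of the proof is the same.
\end{proof}

\section{Shimura curves and explicit reciprocity laws}
\subsection{Bad reduction}
Let $Y$ be the Shimura set, modulo the centre, of a definite quaternion algebra split at $p$. Take the level at $p$ to be $U_1(p^r)$ with $r$ large, so that it is neat. Let $q$ be a prime where the algebra is split and the level maximal. Changing the invariants at $q$ and at one real place gives a Shimura curve, with Jacobian $J$. For $a=\pm1$ let $T_J$ be the part of $(T_pJ\otimes\cO)_\fm$ on which a uniformizer of the division algebra at $q$ acts by $a$. Put
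\[
\cX=\{y\in\cO[Y_0(q)]_\fm:\ w_qy=-ay,\ \Tr y=0\},
\]
where $w_q$ is the Atkin--Lehner involution and $\Tr$ the trace to $Y$. We use the following consequences of the \v Cerednik--Drinfeld uniformization; see \cite[\S1]{Nek12} and \cite[\S4]{Wang}. There is an exact sequence
\begin{equation}\label{CD}
0\to\cX^\vee(1)\to T_J\to\cX\to0,\qquad \cX^\vee=\Hom(\cX,\cO),
\end{equation}
and a Frobenius lift $\phi$ acts on its ends by $aq$ and $a$. For a tame generator $\iota$, the operator $\iota-1$ induces the map $\cX\to\cX^\vee$ given by the natural pairing. The cokernel of this map is the corresponding part of the component group,
\[
\Phi=\cO[Y]_\fm/(T_q-a(q+1)).
\]
Over the unramified quadratic extension of $F_q$, Kummer classes come from $H^1(\cX^\vee(1))$, and their restrictions to inertia compute the specialization to $\Phi$. If $q$ is inert, CM points specialize to the corresponding points of $Y$. Finally, since $\bar\rho$ is absolutely irreducible, $T_J=\rho_\bT\otimes_\bT N$ for a module $N$ over the Hecke algebra $\bT$, where $\rho_\bT$ is the deformation of $\bar\rho$ to $\bT$ \cite{Car}.

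\begin{lm}\label{lower}
Suppose $\rho$ is unramified at $q$. Let $y$ be an $\cO/\uf^i$-valued function on $Y_0(q)$ with the Hecke eigenvalues of $f$, such that $w_qy=-ay$ and $\Tr y=0$. Then $(q-1)y=(1-aV_q)y'$ for a function $y'$ on $Y$.
\end{lm}
\begin{proof}
By Ihara's lemma $\Tr$ is surjective on the part where $w_q=-a$, so $y\in\cX/\uf^i$. The operator $\phi-aq$ induces a Hecke equivariant map $\cX\to T_J$, whose composite with $T_J\to\cX$ is $a(1-q)$. The image of $y$ has the eigenvalues of $f$, so it is fixed by inertia. Hence $(q-1)y$ is orthogonal to $\cX/\uf^i=\ker\Tr$. It therefore lies in the image of the adjoint of $\Tr$.
\end{proof}

\subsection{The two reciprocity laws}
Call an auxiliary prime $\bq$ \emph{admissible} if it is inert, $\rho(\gamma_\bq)=\rho(c)$, and a sign $a_\bq$ has been chosen. Let $T^+_\bq$ be the $(-a_\bq)$-eigenline of $c$. The group $G_{K_\bq}$ acts trivially on $T\otimes\Lambda$. Its first cohomology contains the unramified classes $H_{\rm ur}$ and the \emph{ordinary} classes $H_{\rm ord}=H^1(K_\bq,T_\bq^+\otimes\Lambda)$. Evaluation on Frobenius modulo $T_\bq^+$, and evaluation on inertia, give an isomorphism
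\[
(\fin_\bq,\partial_\bq):(H_{\rm ur}+H_{\rm ord})/(H_{\rm ur}\cap H_{\rm ord})\xrightarrow{\sim}\Lambda^2 .
\]
In Lemma~\ref{cheb1} the sign can be chosen so that $\fin_\bq(b)\neq0$.

Let $S$ be a set of an even number of admissible primes. An \emph{admissible form of level $S$} is a sequence $\varphi=(\varphi_m)$ of $\cO/\uf^{i_m}$-valued ordinary forms, with $i_m\to\infty$, on the definite algebras obtained from $B$ by adding ramification at $S_m$. We require the eigenvalues of $f$ for the $T_\ell$ and $U_x$, and the eigenvalue $a_\bq$ for the uniformizer at each $q_m$. We do not require $\varphi_m\not\equiv0\pmod\uf$. Put $\theta(\varphi)=\lim\theta(\varphi_m)\in\Lambda$.

\begin{prop}\label{reciprocity}
Let $\varphi$ be admissible of level $S$ and let $\bq\notin S$ be admissible. There is a class $\kappa\in H^1_{S\bq}(K,T\otimes\Lambda)$ such that:
\begin{enumerate}
\item $\kappa$ is ordinary at $S$ and at $\bq$, and for $w\mid p$ its image in $H^1(K_w,F^-T\otimes\Lambda)$ is killed by $\fa_w$;
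\item $\partial_\bq\kappa\sim\theta(\varphi)$;
\item for any further admissible $\bq'$, there is an admissible form $\varphi'$ of level $S\bq\bq'$ with $\fin_{\bq'}\kappa\sim\theta(\varphi')$.
\end{enumerate}
\end{prop}
\begin{proof}
We may decrease the $i_m$ as long as they tend to infinity. Put $q=q_m$ and $a=a_\bq$. Then $\varphi_m$ is a functional on $\Phi$. Since $q\equiv-1\pmod p$, the two eigenspaces of $\phi$ split \eqref{CD}, and each is isomorphic to $N$. So $\varphi_m$ gives a Hecke equivariant map $N\to\cO/\uf^{i_m}$, and hence a Galois equivariant map $j_m:T_J\to T/\uf^{i_m}$. It sends $\cX^\vee(1)$ to $T_\bq^+$ by the functional $\varphi_m$.

Form the sum \eqref{theta} with $j_m$ of the Kummer classes of the CM points in place of the values of $\varphi_m$. Degrees cause no trouble after localizing at $\fm$. The classes obtained are norm compatible, because $j_m$ is an eigenvector for the $U_x$. Let $\kappa$ be their limit. The description of Kummer classes above gives (2). Applied at each ramified prime, it shows that $\kappa$ is ordinary at $S\bq$.

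At $w\mid p$, the module $eT_J$ has a saturated ordinary filtration, with quotient $F^-T_J$ given by the character $\psi_\bT:x\mapsto U_x$. Kummer classes have torsion image in $H^1(K_w,F^-T_J\otimes\cO[\Gamma'])$ for each finite quotient $\Gamma'$ of $\Gamma$ \cite[12.5.8]{Nek}. This torsion is a quotient of an $H^0$, so it is killed by all $\psi_\bT(g)[g]-1$. The map $F^+T_J\to F^-T/\uf^{i_m}$ is killed by the constants $\psi(g)-\epsilon\psi^{-1}(g)$, which are not all zero. So this map vanishes after decreasing $i_m$ by a constant. This proves (1).

At $q'=q'_m$ the curve has good reduction. Its supersingular points are rational over the quadratic extension of the residue field, and form the Shimura set ramified at $S_m,q,q'$. Frobenius acts on them as the uniformizer at $q'$, and CM points reduce to the corresponding points of this set \cite[\S3]{CV}. For a supersingular point $y$, evaluate its Kummer class on $\Frob_{q'}^2$, apply $j_m$, and reduce modulo $T^+_{\bq'}$. Call the result $\varphi'_m(y)$. The construction commutes with the Hecke operators and with Frobenius. So $\varphi'$ is admissible, and (3) holds by its definition.
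\end{proof}

\section{Euler system argument}
\begin{proof}[Proof of Theorem~\ref{T1}]
Apply Proposition~\ref{reciprocity} to $\varphi_f$. Let $b\in\Sel(K_\infty,A)$ and $y\in\prod_w\fa_w$. The local pairings of $y\kappa$ with $b$ vanish away from $\bq$. By global reciprocity, $\fin_\bq$ kills $(y\theta(f))^*b$, for every admissible $\bq$. The common kernel of the maps $\fin_\bq$ is a $\Lambda$-module. Its socle lies in $H^1(K,T/\uf)$, so it is zero by Lemma~\ref{cheb1}. Thus $(y\theta(f))^*$ kills the Selmer group. By Lemma~\ref{control}(1) and Proposition~\ref{mu}, its dual is torsion with $\mu=0$.

Now take a slice at $\fP\neq(\uf)$. For a finite set $S$ of admissible primes, let $\Sel_S(j)$ be the Selmer group of $V\otimes\bA_j$ with the ordinary condition at $S$. The induction of $V\otimes\bA_j$ to $G_F$ is symplectic, and all local conditions are self-dual.

For $\bq\notin S$, consider the classes which satisfy the condition $H_{\rm ur}+H_{\rm ord}$ at $\bq$ and the conditions of $\Sel_S(j)$ elsewhere. By global duality, their image under $(\fin_\bq,\partial_\bq)$ is its own orthogonal complement in the hyperbolic plane $\bA_j^2$. Such a submodule is $t^{j-h}\bA_j\oplus t^h\bA_j$ for some $0\leq h\leq j$; compare \cite[\S2.2]{How}. Hence
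\begin{equation}\label{switch}
\dim\Sel_S(j)-\dim\Sel_{S\bq}(j)=2h-j .
\end{equation}
Since the slice is centred at a good point, the local cohomology of $V\otimes\bA$ modulo each local condition is $\bA$-torsion free, and $\Sel_S(j)[t]=\Sel_S(1)$.

We claim that $\dim\Sel_S(j)\leq2o$ for every admissible $\varphi$ of level $S$ with $o=\ord_t\theta(\varphi)<\infty$. We use induction on $o$, and may assume $\Sel_S(1)\neq0$. By Lemma~\ref{cheb1} choose $\bq$ with $\fin_\bq\Sel_S(1)\neq0$. Then $h\geq1$ in \eqref{switch}. Write the image of $\kappa$ in $H^1_{S\bq}(K,V\otimes\bA)$ as $t^i\kappa_0$, with $\kappa_0$ non-zero modulo $t$. The class $\kappa_0$ satisfies the local conditions of $\Sel_{S\bq}$, and $\ord_t\partial_\bq\kappa_0=o-i$. So $h\leq o-i$, and in particular $i<o$.

Choose $\bq'$ such that $\fin_{\bq'}\kappa_0$ is a unit. The form $\varphi'$ of Proposition~\ref{reciprocity} has $\ord_t\theta(\varphi')=i$. Applying \eqref{switch} twice and then the induction hypothesis, we get
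\[
\dim\Sel_S(j)=\dim\Sel_{S\bq\bq'}(j)+2h\leq2i+2(o-i)=2o .
\]
The case $S=\emptyset$ and \eqref{slice} give $\ord_\fP D(f,K)\leq2\ord_\fP\theta(f)$.
\end{proof}

We can now define
\[
\cE(f,K)=\theta(f,K)^2/D(f,K)\in\Lambda .
\]
It is prime to $\uf$, and the main conjecture says that it is a unit.

\begin{lm}\label{quadratic}
Let $F'/F$ be as in Lemma~\ref{artin}, and suppose that $\cE(f,KF')$ is a unit. Then $\cE(f,K)$ divides $\prod_{\tau\neq1}D_\tau$ in $\Lambda[1/p]$. If $[F':F]=2$, then $\cE(f,K)$ is a unit.
\end{lm}
\begin{proof}
Combine Lemmas~\ref{control}(4) and~\ref{artin}. In the quadratic case $f\otimes\tau$ satisfies (ORD), (ST) and (TW), and $\cE(f,K)\cE(f\otimes\tau,K)$ is a unit in $\Lambda[1/p]$. Both factors lie in $\Lambda$ and are prime to $\uf$.
\end{proof}

\section{Level raising at split primes and descent}\label{s:descent}
In this section $p\geq7$, $f$ is not CM, $d$ is even, and every prime dividing $\fn$ splits in $K$. We fix a solvable totally real Galois extension $F'/F$ such that (TW) holds over $L=KF'$.

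\subsection{Level raising}
We consider auxiliary primes $\bq$ split in $K$ such that $\rho(\gamma_\bq)$ has eigenvalues $au,a$, with $a=\pm1$ and $1\ne u\in1+p\Z_p$. We require $1-a[\gamma_\bq]\neq0$ in $\Lambda$. Call $\bq$ \emph{neutral} if it splits completely in $L$, $a=-1$ and $[\gamma_\bq]=1$.

For a finite set $Q$ of such primes, a \emph{lift of $f$ at $Q$} is a sequence of nearly ordinary newforms $g_m$ with coefficients in $\cO$ and $\rho_{g_m}\to\rho$. We require the same weight and the same $\psi|_{\cO_p^\times}$ as $f$, and the same restriction to inertia at every $\ell\notin Q_m$. At $q_m$ we require the unramified twist of the Steinberg representation with sign $a$. Almost all $g_m$ satisfy the assumptions of this section.

\begin{prop}\label{lift}
\begin{enumerate}
\item After adding neutral primes to $Q$, there is a lift of $f$ at $Q$.
\item For every lift, $\lim\cE(g_m,K)\sim\cE(f,K)$.
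\end{enumerate}
\end{prop}
\begin{proof}
(1) Consider lifts of $\bar\rho$ with determinant $\epsilon$, unramified outside $p\fn Q_m$, ordinary at $p$ with the inertial characters of $\rho$, and of Steinberg type at $Q_m$. Since $\pi$ is generic, the local lifting rings at $p\fn$ are smooth at $\rho$ after inverting $p$ \cite[\S1.3]{BLGGT}. Their relative dimensions are $3+[F_v:\Q_p]$ at $v\mid p$ and $3$ elsewhere. At $q_m$ we use the three-dimensional family of conjugates of
\begin{equation}\label{St}
\phi\mapsto a\diag(q_m,1),\qquad\iota\mapsto\smat1\beta01 .
\end{equation}
The tangent spaces define a Selmer group in $H^1_Q(F,\ad^0V)$. Its condition at $\bq$ is the line $H^1(F_\bq,E(1))$, which is complementary to the unramified line. By the Greenberg--Wiles formula, this Selmer group and its dual have the same dimension. If they are non-zero, Lemma~\ref{cheb2} gives a neutral prime at which both have non-zero localization. Adding it lowers the dimension by one. So we may assume that the Selmer group vanishes.

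The global framed deformation ring has a presentation $R_m^{\rm loc}[[x_1,\dots,x_g]]/(h_1,\dots,h_r)$ with $g,r$ bounded. The power series ring has relative dimension at least $r+r_0$, where $r_0$ is the number of framing variables \cite[\S4.1]{Kis}. Modulo a growing power of $\uf$, $\rho$ is congruent to an $\cO$-point of this power series ring. By smoothness and \eqref{St}, that point is the centre of a polydisc of $\cO$-points of full dimension, whose radius is independent of $m$. On this polydisc the $h_i$ are bounded, and their values at the centre tend to $0$.

A vector in the kernel of the limit of their differentials gives a framed cocycle whose class lies in the Selmer group. So the kernel has dimension at most $r_0$, and the limit differential is surjective. Hensel's lemma gives exact solutions $\rho_m\to\rho$. They are modular by ordinary automorphy lifting \cite[Theorem 2.4.1]{BLGGT}. They ramify at $Q_m$, since local components of cusp forms are generic. At $\ell\mid\fn$ the restriction to inertia is constant near the smooth point $\rho$.

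(2) Apply Lemma~\ref{lower} to $\varphi_{g_m}$ at each prime of $Q_m$ in turn. The valuations of $q_m-1$ are bounded. So for a fixed $i$ we have
\[
\uf^i\varphi_{g_m}\equiv\prod_{\bq\in Q}(1-aV_{q_m})\varphi'_m
\]
modulo a growing power of $\uf$. By Ihara's lemma the $\varphi'_m$ are eigenforms of level $\fn$, exactly divisible by $\uf^i$. Their limit is therefore a unit times $\uf^i\varphi_f$. On the points in \eqref{theta}, $V_q$ acts as a Frobenius element above $q$. Hence
\[
\lim\theta(g_m)\sim\theta(f)\prod_{\bq}(1-a[\gamma_\bq]).
\]
The determinants $D^{\Sigma\cup Q_m}$ for $g_m$ and for $f$ have the same limit up to a unit. At each of the two places above $q_m$, the ratio $P_w(f)/P_w(g_m)$ tends to $1-a[\gamma_\bq]^{\pm1}$. At the other places it tends to $1$. So $\lim D(g_m,K)\sim D(f,K)\prod_\bq(1-a[\gamma_\bq])^2$, and (2) follows.
\end{proof}

\subsection{Descent}
\begin{thm}\label{descent}
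If $\cE(f,L)$ is a unit, then so is $\cE(f,K)$.
\end{thm}
\begin{proof}
We use induction on $[F':F]$. Let $F_1\subset F'$ be cyclic of prime degree over $F$. Let $\mathcal F$ be the set of forms $g$ over $F$ with residual representation $\bar\rho$ which satisfy the assumptions of this section and for which $\cE(g,L)$ is a unit. By induction $\cE(g,KF_1)$ is a unit for all $g\in\mathcal F$. By Lemma~\ref{quadratic} we may assume that $[F_1:F]$ is odd.

Suppose that a height one prime $\fP$ divides $\cE(g,K)$ for some $g\in\mathcal F$. For a character $\tau\neq1$ of $\Gal(F_1/F)$, let $r_\tau(g,\fP)$ be the generic dimension of $\Sel(K,V_g\tau\chi)$ on the divisor $Z$ of $\fP$. Choose $(g,\fP)$ with $\sum_\tau r_\tau$ minimal. By Lemmas~\ref{quadratic} and~\ref{control}(3), we can fix $\tau$ with $r=r_\tau\geq1$. We shall construct a pair with a smaller sum.

\emph{Step 1: a point of $Z$.} Choose $h\notin\fP$ such that the points of $Z$ with $h\neq0$ are good, realize all the generic dimensions, and lie on no other component of the divisor of $\cE(g,K)$. Let $\fQ$ run over the minimal primes of $(\fP,ph)$. Each $\Lambda/\fQ$ has dimension $d-1$. So if $p\in\fQ$, the group $\{\gamma:\gamma-1\in\fQ\}$ has rank at most one. As $d\geq2$, we can choose $\gamma_1$ outside these finitely many groups.

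For large $j$, the $p^j$-th cyclotomic polynomial in $\gamma_1$ is a non-unit lying in no $\fQ$. Hence it vanishes at a point $x\in Z$ with $h(x)\neq0$. Put $\gamma_0=\gamma_1^{p^j}$. Then $x\neq1$, $x(\gamma_0)=1$ and $\gamma_0-1\notin\fP$.

\emph{Step 2: a prime.} By Lemma~\ref{cheb2}(1) choose $\gamma\in G_L$ with image $\gamma_0$ and eigenvalues $u\neq1$ and $1$ on $V_g$, such that $\gamma_0-u^{\pm1}\notin\fP$. Let $e_1,e_2$ be the corresponding eigenvectors. Put $W=V_g\tau\otimes\Ind_K^Fx$, with dual $W'=V_g\tau^{-1}\otimes\Ind_K^Fx$. These are absolutely irreducible, and they are not isomorphic since $\tau$ has odd order. Choose non-zero classes $b_0\in\Sel(F,W)$ and $b'\in\Sel(F,W')$.

At a prime $\bq$ with Frobenius $\gamma$, a local class $b$ has two coordinates in $\Ind x=E^2$. They are the $e_2$-component $\fin(b)$ of $b(\phi)$ and the $e_1$-component $\partial(b)$ of $b(\iota)$. Let $J=\diag(1,-1)$, and let $(\,,)$ be the invariant form on $\Ind x$. By Lemma~\ref{cheb2}(2) choose $\bq$ with
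\begin{equation}\label{link}
(J\fin(b_0),\fin(b'))\neq0 .
\end{equation}
Let $(g_m)$ be a lift of $g$ at $\bq$ and some neutral primes. Proposition~\ref{lift}(2) over $L$ shows that $g_m\in\mathcal F$ for almost all $m$. Over $K$ it shows that $\cE(g_m,K)$ has a bounded number of prime factors. It also shows that one of them, $\fP_m=(y_m)$, has a limit $y=\lim y_m$ which lies in $\fP$ and divides $\cE(g,K)$.

\emph{Step 3: limits of Selmer classes.} Let $x_m$ be zeros of $y_m$, defined over a fixed field and tending to a good point. Let $\tau'\neq1$ be a character of $\Gal(F_1/F)$. The Selmer group of $V_{g_m}\tau'x_m$ has dimension at least $r_{\tau'}(g_m,\fP_m)$. A basis of its integral classes stays independent modulo $\uf$, by (TW). So it has a limit consisting of independent classes. These satisfy the Selmer conditions at $\Sigma$, because the torsion of the local groups there is bounded. The local cohomology at the neutral primes is zero. Only the condition at $\bq$ remains to be found.

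First take a point $x'\in Z$ with $h(x')\neq0$ and $x'(\gamma_0)\neq1,u^{\pm1}$. By Weierstrass preparation on a disc through $x'$, it is a limit of zeros of $y_m$. At $x'$ the local cohomology at $\bq$ vanishes. Hence $r_{\tau'}(g_m,\fP_m)\leq r_{\tau'}(g,\fP)$ for all $\tau'$ and almost all $m$. By minimality these are equalities.

\emph{Step 4: the contradiction.} Let $\beta_m\neq0$ be the parameter \eqref{St} of $g_m$ at $q_m$, in a basis tending to $e_1,e_2$. Then $\beta_m\to0$. Fix $\lambda\in E$. Take a small disc through $x$ in the hypersurface $\chi(\gamma_0)=1$ on which $y$ is not identically zero. Automorphisms of $\Gamma$ and translations tending to the identity move it into the hypersurfaces $\chi(\phi)=1+\lambda\beta_m$. So there are zeros $x_m\to x$ of $y_m$ with $x_m(\phi)=1+\lambda\beta_m$.

Let $b=b_1e_1+b_2e_2$ be a local cocycle for $V_{g_m}x_m^{\pm1}$. The relation $\phi\iota=\iota^{q_m}\phi$ gives
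\[
b_2(\iota)=0,\qquad(x_m(\phi)^{\pm1}-1)\,b_1(\iota)=\beta_mb_2(\phi).
\]
Dividing by $\beta_m$, we see that the limit classes satisfy $\fin(b)=\lambda J\partial(b)$. So for every $\lambda$, the Selmer group of $W$ with this condition at $\bq$ has dimension at least $r$.

Let $\lambda\to\infty$. A limit of $r$-dimensional subspaces of these groups satisfies $\partial=0$, so it is all of $\Sel(F,W)$. Thus $b_0$ is a limit of classes $b_\lambda$ with $\fin(b_\lambda)=\lambda J\partial(b_\lambda)$. Global reciprocity for $b_\lambda$ and $b'$ gives $(\partial(b_\lambda),\fin(b'))=0$. Hence $(J\fin(b_\lambda),\fin(b'))=0$, and in the limit this contradicts \eqref{link}.
\end{proof}

\section{Taylor--Wiles construction and congruence numbers}\label{s:TW}
In this section and the next, $p\geq7$ and we assume the following.
\begin{itemize}
\item[(Cyc$_n$)] $K=F(\zeta_p)$ contains $\zeta_{p^n}$, and $K/F$ is unramified at all finite places. The ideal $\fn$ is square-free and all primes dividing $p\fn$ split in $K$. Moreover $K=K_0(\sqrt{\ell_0})$ is quadratic over a CM field $K_0\ni\zeta_p$, where $\ell_0\equiv1\pmod4$ is prime and the primes above $p\ell_0$ split in $K_0/K_0^+$.
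\end{itemize}
Then $B$ is unramified at all finite places. Let $M$ be the module of ordinary forms of level $U^p$, localized at $\fm$. Let $\bT$ be the algebra generated by the $T_\ell$ acting on $M$, and $\lambda_f:\bT\to\cO$ the character of $f$.

Put $\bd=\diag(p,p^{-1})$. Let $U^{(s)}\subset\GL_2(\cO_p)$ consist of the $k$ with $\bd^{\pm s}k\bd^{\mp s}$ integral. Let $\varphi^-$ be the translate of $\varphi$ by the long Weyl element at $p$. Limits in $s$ are taken with $s\to\infty$ and $s\to0$ in $\widehat\Z$. Hida's pairing is
\begin{equation}\label{pairing}
\la\varphi_1,\varphi_2^-\ra=\lim_s\sum_g\frac{\varphi_1(g\bd^s)\,\varphi_2^-(g\bd^{-s})}{\#\mathrm{Aut}(g)},
\end{equation}
where $g$ runs over the Shimura set of level $U^pU^{(s)}$ modulo the centre. Increasing $s$ by one amounts to applying the $U$-operator of $\bd$ to both forms. So the limit exists and factors through $e$.

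The pairing is integral on $M$. Indeed, choose an inert $\ell$ with $a_\ell$ a unit. At Iwahori level at $\ell$ the automorphism groups have order prime to $p$, and there $\varphi_1$ and $V_\ell\varphi_2^-$ pair to $\la\varphi_1,T_\ell\varphi_2^-\ra$.

For $\ell\mid\fn$ let $m_\ell$ be the least valuation of an entry of $\rho(\iota)-1$, with $\iota$ a tame generator.

\begin{prop}\label{defect}
There are $\sh\in\bT$ and $0\neq\xi\in\cO$ such that $\sh\varphi=\xi\la\varphi,\varphi_f^-\ra\varphi_f$ for all $\varphi\in M$, and
\[
\val\xi\leq3\sum_{\ell\mid\fn}m_\ell+\sum_{v\mid p}m_v .
\]
Here $m_v=0$ if $\bar\psi_v^2\neq1$. In general, for an absolute constant $C_0$ and every $\sigma\in I_v$,
\[
m_v\leq C_0([F_v:\Q_p]+3)\val\big((\psi^2(\sigma)-1)(\psi^2(\sigma)-\epsilon(\sigma))\big).
\]
\end{prop}
\begin{proof}
For $v\mid p\fn$ let $R_v$ be the reduced $\cO$-flat ring of local lifts with determinant $\epsilon$ of the following kind. They are unipotent on inertia if $v\mid\fn$, and ordinary with the inertial characters of $\rho$ if $v\mid p$. Taylor--Wiles--Kisin patching \cite{Kis,Ger} gives a power series ring $R$ over $\widehat\bigotimes R_v$ and a maximal Cohen--Macaulay $R$-module $M_\infty$. The quotient of $M_\infty$ by an ideal of $R$ is $M$, on which $R$ acts through $\bT$. The usual auxiliary level only replaces $M$ by $M^2$, which is harmless below.

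Let $\wp$ be the kernel of $\lambda_f:R\to\cO$. Then $\wp/\wp^2\cong\cO^r\oplus\Omega$, with $r=\dim R-1$ and $\Omega$ finite. By prime avoidance, choose $y_1,\dots,y_r\in\wp$ which give a basis of the free quotient and form a system of parameters with $\uf$. Then $R$ is finite over $P=\cO[[y_1,\dots,y_r]]$, and $M_\infty$ is free over $P$. Also $\Omega_{R/P}\otimes_{\lambda_f}\cO\cong\Omega$.

The Fitting ideal of $\Omega_{R/P}$ lies in the Noether different. So there is an element of $R\otimes_PR$, killed by the diagonal ideal, whose image $y\in R$ is such that $\xi=\lambda_f(y)$ generates the Fitting ideal of $\Omega$. This element defines an $R$-linear map $M_\infty\to R\otimes_PM_\infty$. Thus multiplication by $y$ factors through a free module (compare \cite{HJW}). Passing to $M$, we can write $y=\sum j_i\circ j_i'$ with $\bT$-linear maps $j_i':M\to\bT$ and $j_i:\bT\to M$. Put
\[
\sh=\sum_i\la j_i(1),\varphi_f^-\ra\, j_i'(\varphi_f).
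\]
It is killed by $\ker\lambda_f$, and $\lambda_f(\sh)=\xi\la\varphi_f,\varphi_f^-\ra$. So it acts as claimed. It remains to bound $\Omega$, which is the sum of the torsion submodules of the cotangent modules of the $R_v$.

At $\ell\mid\fn$, the matrices of $\phi$ and of $\mathsf N=\iota-1$ satisfy $\tr\mathsf N=\det\mathsf N=0$ and $\mathsf N\phi=a\mathsf N$, with $a$ the sign of $\pi_\ell$. Fixing $\det\phi$ and $\tr\mathsf N$ leaves six variables. At $\rho$ we may take $\mathsf N=\smat0\beta00$. Consider $\det\mathsf N$ and the first row of $\mathsf N\phi-a\mathsf N$. Their Jacobian in $\mathsf N_{21},\phi_{21},\phi_{22}$ is $\pm\beta^3$. This gives the term $3m_\ell$.

At $v\mid p$ we have $\bar\epsilon=1$. If $\bar\psi_v^2\neq1$, the two residual characters are distinct and $H^2(F_v,\bar\epsilon\bar\psi_v^{-2})=0$. So $R_v$ is formally smooth. In general let $z$ be the product in the statement, and $\psi'=\epsilon\psi^{-1}$. Over $R_v$ the trace of $\sigma$ is constant, and
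\[
(\sigma-\psi'(\sigma))\,g\,(\sigma-\psi(\sigma))=0\ \ (g\in G_{F_v}),\qquad(g-\psi'(g))(\sigma-\psi(\sigma))=0\ \ (g\in I_v).
\]
The dual of the cotangent module is a group of cocycles in $\ad^0T\otimes E/\cO$. Multiply such a cocycle by an absolutely bounded power of $z$ and subtract a coboundary, so that it vanishes at $\sigma$. After another bounded power of $z$, the identities make it upper triangular with unramified diagonal. The obstruction to lifting it to an $E$-valued tangent vector then lies in $H^2(F_v,\cO(\psi'/\psi))$, which is killed by $z$. So a bounded power of $z$ kills the torsion of the cotangent module. That module has at most $3([F_v:\Q_p]+3)$ generators.
\end{proof}

\section{Endoscopic congruences}
We keep the setting of Section~\ref{s:TW}. On $G_K$ we have $\epsilon\equiv1\pmod{p^n}$, so $\epsilon^{1/2}$ is defined. Let $\eta$ be the character of $K/F$. Then $\N\fa\equiv\eta(\fa)\pmod{p^n}$ for ideals $\fa$ prime to $p$. Also the norm $\N:\cO_p^\times\to\Z_p^\times$ is trivial modulo $p^n$.

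\begin{thm}\label{top}
Assume $(\mathrm{Cyc}_n)$ and $\val\xi<n$. Then $\cE(f,K)$ is a unit.
\end{thm}

\subsection{Ordinary forms on unitary groups}
For $m=2,3$ let $G_m$ be the unitary group of $K^m$ with the standard form $(\,,)$. At a split place $v$ choose $w\mid v$. Write vectors as pairs $(x,y)$ of a column and a row, with norm $yx$, so that $G_m(F_v)=\GL_m(F_v)$. Write $\fn\cO_K=\fN\overline\fN$. The tame level is the stabilizer of $\sL=\cO_K^m$ and $\sL'=\fN\oplus\cO_K^{m-1}$.

Let $\nu$ be the tautological character of $\Gamma$, or a specialization of it. Let $\nu_p$ be its restriction to $K_p^\times$, and $\nu_w$ its restriction to $F_p^\times=\prod K_w^\times$. On $\cO_p^\times$ put $\psi_2=\psi$ and $\psi_3=\psi\N^{-1/2}$. Let $M_m^+$ be the module of ordinary forms on $G_m$ with central character $\nu^{-1}$ on which upper triangular matrices act by
\[
\diag(t_1,\dots,t_m)\mapsto\psi_m(t_1/t_m)\,\nu_w(t_1t_m)^{-1}.
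\]
Replacing $\nu$ by $\nu^{-1}$ and translating by the long Weyl element changes any superscript $+$ into $-$. Formula \eqref{pairing} pairs $M_m^+$ with $M_m^-$; for $m=3$ we take $\bd=\diag(p,1,p^{-1})$.

Identify $K^2$ with $B$. Then $G_2$ consists of the maps $\bv\mapsto b\bv z^{-1}$ with $\Nrd b=\N_{K/F}z$. The elements of $M_2^+$ are the functions $\varphi(b)\nu(z)$. Here $\varphi$ is an ordinary form on the \emph{principal half} $\eta(\Nrd b)=1$ of the Shimura set of $B$.

Let $\Xi^+(x,y)=\psi_m(x_my_1)\nu_w(x_m/y_1)$ if $x,y$ are integral at $p$ and $x_m,y_1$ are units, and let $\Xi^+=0$ otherwise. Let $n'\in F$ be totally positive and let $\fa$ be the norm of an ideal of $K$, both prime to $p$. Put
\[
\Theta_m(n',\fa)(g)=\sum_{(\fA,\bv)}\nu(\fA)^{-1}\,\mathbf 1_{\fA^{-1}\sL'}(g^{-1}\bv)\,\Xi^+(g^{-1}\bv).
\]
The sum is over fractional ideals $\fA$ prime to $p$ of norm $\fa$ and vectors $\bv\in K^m$ of norm $n'$, modulo the elements of norm one in $K$ prime to $p$. The lattice condition is imposed away from $p$. Put $\delta_m(\fa)=e\Theta_m(1,\fa)$ and $\delta_m^+=\delta_m(\cO_F)$. We need three properties.

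(a) \emph{The $U$-operator of $\bd$ replaces $n'$ by $p^2n'$ in the sum.} Indeed, after rescaling by $p$, the translate of $\Xi^+$ by $\bd$ is the part of $\Xi^+$ where the flag defined by $(x,y)$ is standard to the depth prescribed by $\bd$. The unipotent cosets defining $U$ run simply transitively through the integral flags to that depth.

(b) \emph{Let $T(\fb)$ be the usual Hecke operator on $B$. For a split prime $\ell=w\bar w$ let $T_w$ be the operator of $\diag(\uf_\ell^{-1},1,1)$. Away from the level,}
\[
e\Theta_2(n',\fa)=\psi(n')\,T(n'\fa)\,\delta_2^+,\qquad\delta_3(\ell)=\nu(w)^{-1}(T_w-\N\ell)\,\delta_3^+ .
\]
The first formula is Eichler's description of $T(\fb)$ as the sum over integral elements of reduced norm $\fb$. For the second, let $yx=1$, with $y$ integral and $\uf_\ell x$ integral. Count the lattices which contain the standard one with index $\N\ell$, contain $x$, and on which $y$ is integral. There are $\N\ell+1$ of them if $x$ is integral, and one otherwise.

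(c) \emph{For an ordinary eigenform $\varphi$ on $B$ we have $\la\varphi\nu,\delta_2^-\ra\sim\theta(\varphi)(\nu)$ and $\la\delta_2^+,\varphi^-\nu^{-1}\ra\sim\theta(\varphi)(\nu^{-1})$.} Indeed, the norm one vectors in the support of the test function form one orbit of the level group. The stabilizer of $1\in B$ is $K^\times/F^\times$. So unfolding gives the sum \eqref{theta}.

\subsection{Two Gross formulas}
For functions $\alpha,\alpha'$ on integral ideals, extended by zero, put
\[
[\alpha,\alpha']_\psi(\fa)=\lim_s\sum_{n_1+n_2=p^s}\psi(n_1)\,\alpha(n_1\fa)\,\alpha'(n_2\fa),
\]
with $n_1,n_2$ totally positive and prime to $p$. Write $r_\chi(\fb)=\sum_{\N_{K/F}\fB=\fb}\chi(\fB)$, which equals $r_{\chi^{-1}}(\fb)$. Write $\sigma_1(\fb)=\sum_{\fd\mid\fb}\N\fd$ and $(\alpha|\fd)(\fb)=\alpha(\fb/\fd)$.

\begin{prop}\label{gross}
There is $C_1\in\Q^\times$ such that
\[
\la\delta_3(\fa),\delta_3^-\ra=C_1\sum_{\fd\mid\fn}\N\fd\,[r_\nu,\sigma_1|\fd]_{\psi_3}(\fa).
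\]
For a point $\chi$, let $\delta_{2,\chi}^-$ be $\delta_2^-$ formed with $\nu\chi^{-2}$ and multiplied by $\chi\circ\det$. Then
\[
\la\delta_2(\fa),\delta_{2,\chi}^-\ra=\chi(\fN)^{-1}[r_{\nu/\chi},r_\chi|\fn]_\psi(\fa).
\]
\end{prop}
\begin{proof}
First let $\chi=1$. Let $\be$ be the last basis vector and $H$ its stabilizer. Unfolding both sums expresses the pairing as the limit of
\[
\sum_{(\fA,\bv)}\nu(\fA)^{-1}\int_{H_\bv(F)\backslash G_m(\widehat F)}\mathbf 1_{\fA^{-1}\sL'}(g^{-1}\bv)\,\Xi^+(\bd^{-s}g^{-1}\bv)\ \mathbf 1_{\sL'}(g^{-1}\be)\,\Xi^-(\bd^sg^{-1}\be)\,dg .
\]
The pairs are now also taken modulo $H(F)$, and the level group has volume one. Put $z=p^{2s}(\bv,\be)$, $n_1=z\bar z$ and $n_2=p^{4s}-n_1$.

At $p$ write $\be=(x,y)$ and $\bv=(x',y')$. The integrand vanishes unless $z$ is a unit at $p$. In that case $n_2\neq0$, and $z$ determines the $H(F)$-orbit of $\bv$. Let $g_0$ have first column $p^sx$ and last column $p^sx'$. For $m=3$ let its middle column span $\ker y\cap\ker y'$. Reading off the valuations of the columns of $g^{-1}g_0$ shows that the support at $p$ is $H_\bv(F_p)g_0U^{(s)}$. On it the integrand is $\psi_m(n_1)\nu_p(z)$, up to an error tending to zero with $s$.

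Away from $p$ the integral counts pairs of lattices $(g\sL,g\sL')$ modulo $H_\bv$. Both lattices split off $\be$. The remaining conditions are that $\fB=z\fA$ is integral, and that the projection of $\bv$ to $\be^\perp$ lies in $\fA^{-1}g\sL'$. By Hasse's norm theorem, the classes of pairs $(\fA,z)$ correspond to the pairs $(n_1,\fB)$ with $\fB$ of norm $n_1\fa$. Since $\nu(\fA)^{-1}\nu_p(z)=\nu(\fB)^{-1}$, they contribute $r_\nu(n_1\fa)$.

Let $m=3$. Then $H_\bv=\mathrm U(1)$, and $C_1$ is the volume of its adelic quotient. Put $i=\ord_\ell(n_2\fa)$. In a Hermitian plane, the number of self-dual lattices containing a vector whose norm has valuation $i$, modulo its stabilizer, is $\sigma_1(\ell^i)$. For inert $\ell$ these are the vertices of one type in a ball of radius $i$ in the tree. For split $\ell$ the count is $\sum_{0\le i_1\le i_2\le i}\#(\cO_F/\ell^{i_2-i_1})^\times$. For $\ell\mid\fn$ we must also choose a sublattice of index $\N\ell$ containing the vector. There is one if its column is primitive, and there are $\N\ell+1$ otherwise. The total is $\sigma_1(\ell^i)+\N\ell\,\sigma_1(\ell^{i-1})$. This proves the first formula.

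Let $m=2$. Then $H_\bv=1$. Let $z'$ be $p^{2s}$ times the coordinate of $\bv$ on $\be^\perp$. The lattices correspond to the integral ideals $\fB'$ of norm $n_2\fa/\fn$, and $\det g$ generates $z'\fA\fN^{-1}\fB'^{-1}$ away from $p$. At $p$ we have $\det g_0=\pm z'_w$. So a general $\chi$, together with the change in $\Xi^-$, multiplies the term by $\chi(\fB\fB'^{-1}\fN^{-1})\chi_w(n_2/n_1)$. As $n_2/n_1\to-1$, the second formula follows.
\end{proof}

Since $\bar\rho|_{G_K}$ is absolutely irreducible and $p$ is odd, every element of $\bT$ is the trace of an element of $\cO[[G_{K,\Sigma}]]$. Using an idempotent, we represent $\sh$ by an element which kills every representation without the residual constituent $\bar\rho$. It is a limit of sums $\sum c_\ell\Frob_w$ over split primes. All the formulas below are continuous, so we write simply $\sh=\sum c_\ell T_\ell$ and $\sh[\alpha,\alpha']=\sum c_\ell[\alpha,\alpha'](\ell)$. Propositions~\ref{defect} and~\ref{gross}, with (b) and (c), give
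\begin{equation}\label{central}
\sh[r_{\nu/\chi},r_\chi|\fn]_\psi\sim\xi\,\theta(f)(\nu)\,\theta(f)(\nu\chi^{-2}).
\end{equation}
The same formula at a level $\fd\mid\fn$ with $\fd\neq\fn$ gives $\sh[r_\nu,r_1|\fd]_\psi=0$, because $\sh$ kills old forms. Define
\[
\Phi^+=\sum_\ell c_\ell\,\N\ell^{-1/2}\,\delta_3(\ell),\qquad\cL=C_1^{-1}\la\Phi^+,\delta_3^-\ra\in\Lambda .
\]
Modulo $p^n$ we have $\psi_3\equiv\psi$ and $\sigma_1(\fb)\equiv\sum_{\fd\mid\fb}\eta(\fd)=r_1(\fb)$. Hence
\begin{equation}\label{key}
\cL\equiv(\text{unit})\cdot\xi\,\theta(f)^2\pmod{p^n}.
\end{equation}

\subsection{The endoscopic family has no zeros}
\begin{lm}\label{CM}
There are a point $\chi_0$ and an ordinary eigenform $\varphi_0$ on $B$ of tame level one such that $\theta(\varphi_0)\neq0$ and $T(\fb)\varphi_0=\la\N\fb\ra^{1/2}r_{\chi_0}(\fb)\varphi_0$ for $\fb$ prime to $p$.
\end{lm}
\begin{proof}
Choose $\chi_0$, coming from $K_0$, such that $\lambda_0=\chi_0\epsilon^{1/2}$ is a Hecke character whose infinity type is a $p$-ordinary CM type. Then $\Ind\lambda_0$ has determinant $\epsilon$ and is unramified outside $p$. It gives an ordinary weight two form $\varphi_0$ with the stated eigenvalues.

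Twisting a conjugate symplectic character which is unramified at inert primes by a finite order anticyclotomic character multiplies its root number by $(-1)^i$. Here $i$ is the sum of the conductor exponents of the twist at the inert primes \cite[\S3]{GGP}. The root number of $\lambda_0$ is a product of two root numbers over $K_0$, for characters differing by the quadratic character of $\sqrt{\ell_0}$. This is ramified only at split primes. So the root number of $\lambda_0$ is $+1$.

Suppose that $\varphi_0$ vanishes on the principal half. Take an inert $\ell$. Then $V_\ell\varphi_0$ is non-zero on that half. By \cite[Corollary 2.10]{CV} and Fourier inversion, it has a non-zero toric period against a character $\chi$ of conductor dividing $\ell p^\infty$. If $\chi$ were unramified at $\ell$, this period would be a multiple of the eigenvalue of $T_\ell$, which is zero. So $\lambda_0\chi$ has root number $-1$. But Waldspurger's formula shows that its central value is non-zero, a contradiction.

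Thus $\varphi_0$ is non-zero on the principal half. Being cuspidal, it is non-constant on a component there. The proof of Proposition~\ref{mu}, in characteristic zero, now gives $\theta(\varphi_0)\neq0$.
\end{proof}

\begin{prop}\label{primitive}
The form $\Phi^+$ is non-zero at every point $\nu$.
\end{prop}
\begin{proof}
Suppose that $\Phi^+=0$ at $\nu$. By (a), $\Phi^+$ is a limit of sums over vectors of norm $p^s$. This limit remains zero if $\Xi^+$ is multiplied by any continuous function on its support which is invariant under scaling by $\cO_{K,p}^\times$. Indeed, on the isotropic cone such a function depends only on the flag. For the characteristic function of a class of flags of depth $j$, the new limit is a right translate of $U^{-j}\Phi^+$, by the proof of (a). The general case follows by uniform approximation.

Write $K^3=K\oplus K^2$, with $\fN$ in the first summand. Choose the coordinates at $p$ so that this summand is the middle one. For a point $\chi$ put $\nu'=\nu/\chi$. Let $\psi_0$ be the weight of $\varphi_0$, and let $\Xi_0^+$ be the function $\Xi^+$ on $K_p^2$ formed with $\psi_0$ and $\nu'$. We may replace $\Xi^+$ by
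\[
(z,\bv)\mapsto\psi_3(z\bar z)\,\chi_p(z)\,\psi_0((\bv,\bv))^{-1}\,\Xi_0^+(\bv),
\]
supported where $z$ and $(\bv,\bv)$ are units, since it has the same homogeneity.

Restrict the resulting zero function to $\mathrm U(1)\times G_2$. Sum it against $\chi$ on $\mathrm U(1)$, and pair it with $\varphi_0^-\nu'^{-1}$ on $G_2$. The sum over $z$ of norm $n_1$ gives $\psi_3(n_1)r_\chi(n_1\ell/\fn)$. By (b) and (c), the sum over $\bv$ of norm $n_2$ gives $\la\N(n_2\ell)\ra^{1/2}r_{\chi_0}(n_2\ell)\,\theta(\varphi_0)(\nu'^{-1})$. Both statements hold up to a fixed non-zero constant. As $n_2\to-n_1$, the half powers of the norms cancel. We obtain
\[
\theta(\varphi_0)(\chi/\nu)\cdot\sh[r_{\chi_0},r_\chi|\fn]_\psi=0 .
\]
By \eqref{central}, this says that $\theta(\varphi_0)(\chi/\nu)\,\theta(f)(\chi_0\chi)\,\theta(f)(\chi_0/\chi)=0$ for every $\chi$. Each factor is a non-zero Iwasawa function of $\chi$, a contradiction.
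\end{proof}

\subsection{Construction of Selmer classes}
\begin{prop}\label{ribet}
$\cL$ divides $D_{\epsilon^{-1/2}}$ in $\Lambda[1/p]$, provided that both are non-zero.
\end{prop}
\begin{proof}
\emph{Step 1: families.} Let $\mathcal W=\cO[[\cO_p^\times/\text{torsion}]]$ and $\bR=\mathcal W[[\Gamma]]$. Multiply $\psi$ by the tautological character of $\mathcal W$. We get modules $\mathbf M^\pm$ over $\bR$ and elements $\boldsymbol\delta^\pm$ specializing to $\delta_3^\pm$. Call a point of $\bR$ classical if $\psi_3$ and $\nu$ have finite order there. Such points are Zariski dense.

We use Hida theory for definite unitary groups \cite[\S\S2--3]{Ger}. After inverting $p$, the modules $\mathbf M^\pm$ are finite projective and the pairing is perfect. At classical points they specialize to ordinary automorphic forms with trivial archimedean component. The algebra $\bH$ generated by the good split Hecke operators and the $U$-operators is finite, torsion free and reduced. It carries a three-dimensional pseudo-character with $\Frob_w\mapsto T_w/\N\ell$, unramified outside $p\fn$. On each component let $r$ be the associated semisimple representation. By local-global compatibility at the classical points:
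\begin{itemize}
\item at $w\mid p$ we have $\prod_{i=1}^3(r(g_i)-\chi_i(g_i))=0$ for $g_i\in G_{K_w}$, where the $\bH$-valued characters $\chi_1,\chi_2,\chi_3$ restrict on inertia to $\psi^{-1}\nu\epsilon^{1/2}$, $1$ and $\psi\nu\epsilon^{-1/2}$;
\item at $w\mid\fn$ inertia is unipotent, and $r(\iota)-1$ has rank at most one.
\end{itemize}

Call a component \emph{endoscopic} if $r=r'\oplus1$. The elements $\boldsymbol\delta^\pm$ are supported on endoscopic components. Indeed, at a classical point they lie in representations with a non-zero period over $H=\mathrm U(2)$. That period is a Fourier coefficient of the theta lift to $\mathrm U(1,1)$. So the lift is non-zero, and the unramified theta correspondence gives $r=r'\oplus1$; compare \cite{GRS}.

Consider an endoscopic component with $\bar r'=\bar\rho$. At a classical point $r'$ is automorphic, by Rogawski's classification \cite{Rog} and the irreducibility theorem of Blasius and Rogawski \cite[Theorem 2.2.1]{BR}. We have $\det r'=\nu^2$ and $r'^c\cong r'^\vee$, so $r'\nu^{-1}\epsilon$ is invariant under $c$. It thus comes from a nearly ordinary Hilbert form of weight three, character $\eta$ and tame level dividing $\fn$. Its twist by $\la\epsilon\ra^{-1/2}$ is an ordinary form on $B$ in our sense. By density, the traces of $r'\nu^{-1}\epsilon^{1/2}$ factor through the $\mathcal W$-adic Hecke algebra of $B$ at $\fm$. That algebra is \'etale over $\mathcal W$ at all points of the weight of $f$, by the control theorem and multiplicity one.

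By (b), $\Phi^+$ is obtained by applying $\sh$ to $\delta_3^+$ through $r'\nu^{-1}\epsilon^{1/2}$. So $\Phi^+$ is $\lambda_f(\sh)\ne0$ times the part of $\delta_3^+$ which belongs to $\rho\nu\epsilon^{-1/2}\oplus1$.

\emph{Step 2: a congruence.} Take a slice at $\fP\neq(\uf)$ with centre $x$, and put $j=\ord_\fP\cL$. We may assume $j>0$. Each inertia group at $p$ has rank at least two in $\Gamma$. So for general $x$ the $\chi_i$ are distinct on inertia at $x$. Let $\bR_x$ be the completion of $\bR$ at $(\psi,x)$. Let $\bH_x$ and $\mathbf M_x^\pm$ be the completions at $\rho x\epsilon^{-1/2}\oplus1$.

Suppose $r$ is reducible on a component through this point. Its one-dimensional constituent restricts to $\chi_2$ at $p$. It is therefore everywhere unramified, hence of finite order, hence trivial. So the component is endoscopic. By \'etaleness, the reducible components give a single quotient $\bH_x/I=\bR_x$. Let $\bH'=\bH_x/I'$ be the quotient given by the other components. Then $II'=0$.

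The images $\boldsymbol\delta_x^\pm\in\mathbf M_x^\pm$ are killed by $I$. By Proposition~\ref{primitive} they are non-zero modulo the maximal ideal of $\bR_x$. The module $\mathbf M_x^+[I]$ has rank one, by multiplicity one for $\mathrm U(3)$ \cite{Rog} and the uniqueness of spherical, new and ordinary vectors. Hence it is generated by $\boldsymbol\delta_x^+$. Choose $\Psi$ with $\la\Psi,\boldsymbol\delta_x^-\ra=1$. For $y\in I'$ we have $y\Psi\in\bR_x\boldsymbol\delta_x^+$. So the image $\la y\Psi,\boldsymbol\delta_x^-\ra$ of $y$ in $\bR_x$ is a multiple of $\la\boldsymbol\delta_x^+,\boldsymbol\delta_x^-\ra$. On the slice this pairing is a non-zero constant times $\cL$. We obtain a surjection $\bH'\to\bA_j$ under which the pseudo-character becomes that of $W\oplus1$, where $W=V\epsilon^{-1/2}\otimes\bA_j$.

\emph{Step 3: extensions.} We apply \cite[Theorems 1.4.4 and 1.5.5]{BC}. The image of $\bH'[G_K]$ is a generalized matrix algebra of type $(2,1)$. Its upper right module $\mathbf B$ is finite, and it is faithful since $r$ is irreducible on every component of $\bH'$. Its Fitting ideal is therefore zero, and $\mathbf B\otimes\bA_j$ has length at least $j$. The upper right block defines an extension
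\[
0\to W\otimes\mathbf B\to\mathcal Y\to\bA_j\to0,
\]
and pushing it forward gives an injection $\Hom(\mathbf B,\bA_j)\to H^1(G_{K,\Sigma},W)$.

We check the local conditions. At $w\mid\fn$, the upper left block of $r(\iota)-1$ has a unit entry. As the rank is at most one, the last column is a multiple of one of the first two. So the class is unramified. At $w\mid p$ consider $\mathcal Y/(F^+W\otimes\mathbf B)$, whose constituents are $\chi_3$ and $1$. For suitable $g_1$ the operator $g_1-\chi_1(g_1)$ is invertible on it. Hence $(g_2-1)(g_3-\chi_3(g_3))$ kills it for all $g_2,g_3$. Choose $g_3$ with $\chi_3(g_3)\neq1$ at $x$. The image of $g_3-\chi_3(g_3)$ then consists of invariant vectors and maps onto $\bA_j$. So this quotient splits.

Thus $\dim\Sel(K,W)\geq j$, and \eqref{slice} gives $\ord_\fP D_{\epsilon^{-1/2}}\geq j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{top}]
Write $D=D(f,K)$. All primes dividing $\fn$ split, so $D_{\epsilon^{-1/2}}\equiv D\not\equiv0\pmod\uf$ up to a unit. By \eqref{key} and $\val\xi<n$, the element $\cL/\xi$ lies in $\Lambda$ and is congruent modulo $\uf$ to a unit times $\theta(f)^2$. In particular it is prime to $\uf$. So Proposition~\ref{ribet} shows that it divides $D_{\epsilon^{-1/2}}$ in $\Lambda$. Hence $\theta(f)^2=\cE(f,K)D$ divides $D$ in the domain $\Lambda/\uf$, and $\cE(f,K)$ is a unit.
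\end{proof}

\section{Finish of the proof}
\begin{proof}[Proof of Theorem~\ref{T2}]
Choose an imaginary quadratic field $k$ in which $p$ and the primes below $\fn$ split. Let $F_1$ be the real subfield of $Kk$. By \cite[Lemma 4.1.2]{CHT}, choose a solvable totally real Galois extension $F_2/F_1$, split at $p$, over which $\rho$ is unipotently ramified away from $p$. Choose a prime $\ell_0\equiv1\pmod4$, split in $k$, such that $p$ splits in $\Q(\sqrt{\ell_0})$. We make each choice linearly disjoint from the earlier fields and from the field cut out by $\bar\rho$. Put
\[
L_n=F_2k(\zeta_{p^n},\sqrt{\ell_0}).
\]
Then $L_n=L_n^+k=L_n^+(\zeta_p)$, so $L_n/L_n^+$ is unramified at all finite places. The conditions (ORD), (ST), (TW) and $(\mathrm{Cyc}_n)$ hold over $L_n$. Suppose that $\val\xi<n$ over $L_n$ for some $n$. Then $\cE(f,L_n)$ is a unit by Theorem~\ref{top}. So $\cE(f,Kk)$ is a unit by Theorem~\ref{descent}, and $\cE(f,K)$ is a unit by Lemma~\ref{quadratic}.

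The primes above $\fn$ are unramified and finitely decomposed in the tower $(L_n)$. Hence $\sum_\ell m_\ell$ is bounded independently of $n$. The completions of $L_n^+$ above $p$ are the fields $K_w(\zeta_{p^n})$. Under (NA) we therefore have $m_v=0$ for all $v$, and Proposition~\ref{defect} gives $\val\xi<n$ for large $n$. This proves the theorem under (NA).

Now assume (MO). Take the Hida family through $f$ over the line of weights $\psi\cdot(1+X)^{\log_p\N(\cdot)/p}$. Its coefficient ring is a domain finite over $\cO[[X]]$. For a $p$-power root of unity $\zeta$ let $f_\zeta$ be a member above $X=\zeta-1$. For $\zeta$ of large order, $f_\zeta$ is not CM, has tame level $\fn$, and satisfies (ORD), (ST) and (TW).

A non-zero entry of a monodromy operator of the family divides a non-zero element of $\cO[[X]]$. So the $m_\ell$ of $f_\zeta$ are bounded as the order of $\zeta$ grows. Fix $n$ with $3\sum m_\ell<n-1$ for all such $\zeta$. For each $v\mid p$ of $L_n^+$, fix $\sigma\in I_v$ with $\epsilon(\sigma)\neq1$ and $\psi(\sigma)\equiv1\pmod p$. The resulting bound for $m_v$ tends to zero as the order of $\zeta$ grows. Hence $\cE(f_\zeta,K)$ is a unit for some $\zeta$.

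It remains to compare $f$ and $f_\zeta$ modulo $\uf$. By (MO) their quaternionic forms agree up to a unit, and so do their theta elements. For $w\mid\fn^-$ impose on $C^\Sigma$ the local condition $\tau_{\leq1}R\Gamma(K_w,T)\otimes\Lambda$. This divides its determinant by $P_w$. Modulo $\uf$ this condition consists of $H^0(K_w,T/\uf)$ and $H^1(K_w,T)/\uf$. The latter is self-dual. It lies in the image of $H^1(K_w,F^+T/\uf)$, where $F^+$ is the Steinberg line, and that image is isotropic. So the two are equal.

By (MO), the residual lines $F^+$ at $p\fn^-$ are the same for $f$ and $f_\zeta$. The factors $P_w$ at split primes are congruent and prime to $\uf$. Thus $D(f,K)\equiv D(f_\zeta,K)\not\equiv0\pmod\uf$ up to a unit, and $\cE(f,K)$ is a unit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C3}]
The sequence \eqref{PT} also holds over $\Lambda_\fp$, and its terms at $p$ vanish by hypothesis. The determinant $D^\Sigma$ commutes with specialization. So do the $P_w$, because split primes have non-trivial Frobenius in $\Gal(K_{\fp,\infty}/K)$. The image of $\theta(f)$ is non-zero by Proposition~\ref{mu}. So the equality follows from Theorem~\ref{T2}.

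Now assume Wang's hypotheses, with $p$ unramified in $K$. The inequality $p>k+1$ and (PO) show that $\bar\rho$ is not scalar at $v\mid p$ and that $\bar\psi_v$ is non-trivial on $G_{K_w}$. Condition $(\mathrm{CR}^+)(3)$ shows that $\bar\rho$ is not scalar at $\fn^-$. Multiplicity one is \cite[Section 9]{Wang}. So (MO) holds.

Finally, the squares of our theta element and of the one in \cite{Wang} have the same interpolation property, up to a constant, a unit and the multipliers at the primes $v\mid p$ with $v\neq\fp$. These multipliers are units if $k>2$, and by (PO) if $k=2$. Both elements are prime to $\uf$, by Proposition~\ref{mu} and \cite{Hung}. So they generate the same ideal.
\end{proof}

\end{document}
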